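\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\dv}{div}

\title{Minkowski's conjecture\\ on products of inhomogeneous linear forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that every translate of a unimodular lattice in $\R^n$ contains a point whose coordinates have product at most $2^{-n}$ in absolute value, and we determine the cases of equality. The proof shows that every convex body of volume $n^n/n!$ has an image under a positive diagonal matrix of determinant one whose lattice translates cover $\R^n$.
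\end{abstract}

\section{Introduction}
A lattice $\Lambda\subset\R^n$ is unimodular if it has covolume one, and its translates $\Gamma=x+\Lambda$ are then called unimodular grids. A classical problem in the geometry of numbers asks how small the function
\[
\Nm\colon\R^n\to[0,\infty),\qquad \Nm(y):=|y_1\cdots y_n|
\]
must become on such a grid. This function is invariant under the matrices
\[
e^u:=\mathrm{diag}(e^{u_1},\ldots,e^{u_n}),\qquad u\in E:=\{u\in\R^n\mid u_1+\ldots+u_n=0\},
\]
and its minimum on the grid $e^u(\Z+\frac12)^n$ is $2^{-n}$. The conjecture attributed to Minkowski says that these grids are the worst ones:
\begin{description}
\item[Inequality] Every unimodular grid $\Gamma$ contains a point $y$ with $\Nm(y)\leq2^{-n}$.
\item[Equality] It contains a point with $\Nm(y)<2^{-n}$, unless $\Gamma=e^u(\Z+\frac12)^n$ for some $u\in E$.
\end{description}
Minkowski settled the case $n=2$, and Remak, Dyson and Skubenko the cases $n=3,4,5$, see \cite{GL}. McMullen \cite{McM} obtained $n=6$ by combining a topological theorem on orbits of the diagonal group with a covering estimate of Woods. The same route led to $n=7,8$ in work of Hans-Gill, Raka and Sehmi, and to $n=9,10$ in work of Kathuria and Raka, see \cite{KR} and the references there. It cannot cover all dimensions, since Woods' estimate is false for large $n$ \cite{RSW}.

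For general $n$, the best bound known to us is Chebotarev's $2^{-n/2}$, with later improvements by subexponential factors \cite{GL}. Shapira and Weiss \cite{SW} proposed to work with stable lattices, and Solan \cite{Sol} found such a lattice in every orbit of the diagonal group. In this way the inequality would follow from a sharp form of the slicing conjecture for symmetric bodies, see \cite{RS}. Recent estimates for covering radii under a stability assumption can be found in \cite{LRR}. Our main result is unconditional.

\begin{theorem}\label{thm1}
Both parts of Minkowski's conjecture hold for every $n\geq1$.
\end{theorem}

We deduce it from a sharp covering theorem. Fix a unimodular lattice $\Lambda$. The covering radius of a convex body $K\subset\R^n$ is
\[
\mu(K):=\min\{\kappa>0\mid\text{every translate of $\kappa K$ meets $\Lambda$}\}.
\]
We call a family of convex bodies $(K_u)_{u\in E}$ admissible if
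\begin{itemize}
\item $K_u$ depends continuously on $u$ in the Hausdorff metric, and
\item there is $\rho\geq1$ with $B_{1/\rho}\subset e^{-u}K_u\subset B_\rho$ for all $u$, where $B_\rho$ is the closed Euclidean ball of radius $\rho$ about the origin.
\end{itemize}
The basic example is $K_u=e^uK$, where $K$ is a convex body with the origin in its interior.

\begin{theorem}\label{thm2}
If $\Lambda$ is a unimodular lattice and $(K_u)_{u\in E}$ is an admissible family, then there is $u\in E$ with
\[
\mu(K_u)^n\vol(K_u)\leq\frac{n^n}{n!}.
\]
\end{theorem}

\begin{Remark}
The constant is optimal, as $\Lambda=\Z^n$ and the diagonal images of the unit ball of $\ell^1$ show. For this ball, Theorem \ref{thm2} and the inequality of arithmetic and geometric means already give the first part of the conjecture. Theorem \ref{thm1} implies that the Euclidean minimum of a totally real number field of degree $n$ and discriminant $d$ is at most $2^{-n}\sqrt d$.
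\end{Remark}

The plan of the proof resembles the computation of the symplectic capacities of $\T^n\times K^*$ by Benedetti, Bimmermann and Zehmisch \cite{BBZ}. They bound the capacity from below by a large model domain placed around one fibre. They bound it from above by passing to a lattice basis adapted to a shortest vector, in which $\T^n\times K^*$ lies in a product of annuli. The bounds agree, so a short closed subgroup is the only obstruction.

We make a similar comparison on the complex torus $(\C^*)^n$. The domain is replaced by the Laurent polynomials whose Newton polytopes fit into a given body, and the model domain by a singularity at the unit element. If the singularity can be isolated, it produces lattice points. If not, it spreads along a subtorus, and an adapted lattice basis exhibits a short lattice vector vanishing on this subtorus. The diagonal group has just enough parameters to escape from the second alternative. No symplectic theorem is used in the argument.

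Several tools are borrowed. The threshold $\delta$ below is a weighted version of the invariant of Fujita and Odaka \cite{FO}, see also \cite{BJ}, and our estimate for it is the count of jets used by Fujita \cite{Fuj}. Bases adapted to two valuations and smallest minimizing centres come from \cite{AZ,Zhu}. Isolating a singularity in order to obtain sections is the standard method for adjoint linear series \cite[Chapter 10]{Laz}. Orders of vanishing at the unit of the torus were related to lattice width and to lattice points in \cite{AI}, and they enter the proof of Ehrhart's volume conjecture in \cite{OAI}. Finally, Lemma \ref{top} is a local form of Solan's covering argument \cite{Sol}, which extends McMullen's \cite{McM}. We include a proof of it.

One would like to have an analogue for number fields with complex places. There the relevant group has fewer than $n-1$ parameters, and Lemma \ref{top} does not apply.

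\section{Proof of Theorem \ref{thm2}}
The case $n=1$ is clear, so let $n\geq2$. After rescaling each body and enlarging $\rho$, we may assume that $\vol(K_u)=1$ for all $u$. We write $|y|_u:=|e^{-u}y|$ for $y\in\R^n$.

Let $G:=\mathrm{Hom}(\Lambda,\C^*)\cong(\C^*)^n$, with unit element $\one$. The regular functions on $G$ are the Laurent polynomials, that is, the finite linear combinations of the characters $\chi^m$, $m\in\Lambda$. The Newton polytope of such a function is the convex hull of its exponents.

By a valuation we mean the order of vanishing $v$ along a prime divisor $P$ on a smooth variety $X$ with a proper birational morphism $X\to G$. Its centre is the image of $P$, an irreducible closed proper subset of $G$. Its log discrepancy is $a(v):=1+v(K_{X/G})$. For example, the order of vanishing at $\one$ is a valuation with $a(\ord_\one)=n$.

An effective real divisor $\Delta$ on $G$ is log canonical if $v(\Delta)\leq a(v)$ for all $v$. In this case the valuations with $v(\Delta)=a(v)$ are its log canonical places, and their centres are its log canonical centres. We use four standard facts.
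\begin{enumerate}
\item[(F1)] If $\sum c_i\dv(s_i)$ is log canonical and $0<\epsilon<1$, then $\prod|s_i|^{-2(1-\epsilon)c_i}$ is locally integrable \cite[Section 9.3.D]{Laz}.
\item[(F2)] If $s\neq0$ is a regular function and $z$ lies in the centre of $v$, then $v(s)\leq a(v)\ord_z(s)$ \cite[Proposition 9.5.13]{Laz}.
\item[(F3)] Every irreducible component of the intersection of two log canonical centres of $\Delta$ is a log canonical centre of $\Delta$, see \cite[Proposition 1.5]{Kaw} and, for real coefficients, \cite[Theorem 2.4]{Fujino}.
\item[(F4)] Take a log resolution of a divisor $D$, and let $P_i$ be the components of the resulting normal crossing divisor. Let $\mathcal P$ be the finite set of orders of vanishing along the $P_i$ and along the components of their intersections. An effective $\Delta$ supported in $D$ is log canonical if and only if $v(\Delta)\leq a(v)$ for all $v\in\mathcal P$. If it is, each of its log canonical centres is the centre of a log canonical place in $\mathcal P$. For the valuation attached to a component of an intersection, $a(v)$ and $v(\Delta)$ are the sums of the corresponding numbers for the $P_i$ involved \cite[Section 2.3]{KM}.
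\end{enumerate}
A basis of a finite-dimensional vector space is adapted to a filtration if every subspace of the filtration is spanned by basis vectors. Any two filtrations have a common adapted basis \cite[Lemma 3.1]{AZ}.

\subsection{Lower bound at the unit element}
Fix an integer $r\geq1$, which will tend to infinity at the end, and put
\[
N:=\binom{n+r}{n},\qquad \lambda:=N^{1/n}\leq r+1\leq2r,\qquad Q_u:=\lambda K_u.
\]
Let $\Pi$ be a fundamental parallelepiped of $\Lambda$. For a finite set $A\subset\Lambda$, define
\[
\Pi_A(u):=\{t\in\Pi\mid(t+Q_u)\cap\Lambda=A\},\qquad p_A(u):=\vol(\Pi_A(u)).
\]
On a bounded subset of $E$, only finitely many $p_A$ are non-zero. They are continuous by dominated convergence, because for almost every $t$ the boundary of $t+Q_u$ misses $\Lambda$. The sets $m-\Pi$, $m\in\Lambda$, tile $\R^n$. Hence, for every continuous function $\varphi$,
\begin{equation}\label{unfold}
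\sum_A\int_{\Pi_A(u)}\sum_{m\in A}\varphi(m-t)\,\dd t=\int_{Q_u}\varphi(y)\,\dd y.
\end{equation}
In particular $\sum_Ap_A(u)|A|=N$. Also $\sum_Ap_A(u)=1$, where the empty set is included.

Let $V_A$ be the span of the characters $\chi^m$ with $m\in A$. A valuation $v$ filters $V_A$ by the subspaces $\{s\mid v(s)\geq j\}$. Let $S_A(v)$ be the sum of the values of $v$ on an adapted basis. This is the maximum of the same sum over all bases. We set
\[
S_u(v):=\sum_Ap_A(u)S_A(v),\qquad \delta(u):=\inf_{S_u(v)>0}\frac{a(v)}{S_u(v)}.
\]

Let $d_1\leq d_2\leq\ldots$ be the degrees of all monomials in $n$ variables. Then $d_i\leq r$ for $i\leq N$, and $d_i>r$ for $i>N$. The first $N$ monomials correspond to the monomials of degree $r$ in $n+1$ variables, so by symmetry $d_1+\ldots+d_N=\frac{nr}{n+1}N$. For a basis of $V_A$ adapted to $\ord_\one$, the leading Taylor terms at $\one$ are linearly independent. Therefore
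\[
S_A(\ord_\one)\geq d_1+\ldots+d_{|A|}\geq\frac{nr}{n+1}N+r(|A|-N).
\]
Averaging over $A$ gives $S_u(\ord_\one)\geq\frac{nr}{n+1}N$, and so
\begin{equation}\label{delta}
\delta(u)\leq\frac{n+1}{rN}\qquad\text{for all }u\in E.
\end{equation}

\subsection{The smallest centre}
We call $v$ a minimizer at $u$ if $a(v)=\delta(u)S_u(v)$, and we call its centre a minimizing centre at $u$.

\begin{lemma}\label{centre}
For every $u\in E$, there is a minimizing centre $Z(u)$ through $\one$ which is contained in all minimizing centres through $\one$. It is a subtorus of $G$ different from $G$. Moreover, $Z(u)\subset Z(u')$ for all $u'$ sufficiently close to $u$.
\end{lemma}

\begin{proof}
We work in a bounded open subset of $E$. Let $\mathcal A$ be the finite collection of non-empty sets $A$ for which $p_A$ does not vanish identically there. A frame $\mathbf s$ is a choice of a basis $\mathbf s_A$ of $V_A$ for each $A\in\mathcal A$. It defines the divisors
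\[
D_A:=\sum_{s\in\mathbf s_A}\dv(s),\qquad D_{\mathbf s}(u):=\sum_{A\in\mathcal A}p_A(u)D_A.
\]
We have $v(D_{\mathbf s}(u))\leq S_u(v)$, with equality if the frame is adapted to $v$. Consequently:
\begin{itemize}
\item[$(*)$] The divisor $\delta(u)D_{\mathbf s}(u)$ is log canonical, and all its log canonical places are minimizers at $u$. Conversely, a minimizer at $u$ is a log canonical place of this divisor whenever $\mathbf s$ is adapted to it.
\end{itemize}

For each frame, choose a log resolution of $\sum_AD_A$, and let $\mathcal P(\mathbf s)$ be the set of valuations in (F4). We can make these choices so that only finitely many integer vectors
\[
\big(a(v),(v(D_A))_{A\in\mathcal A}\big),\qquad v\in\mathcal P(\mathbf s),
\]
occur as $\mathbf s$ runs through all frames. Indeed, the frames form an algebraic variety. Over any irreducible subvariety, take a log resolution of the universal divisor. By generic smoothness, over a dense open subset it restricts to log resolutions of the fibres with the same multiplicities and discrepancies. Noetherian induction gives the assertion.

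It follows that the functions
\[
u\mapsto\frac{v(D_{\mathbf s}(u))}{a(v)},\qquad\text{$\mathbf s$ a frame},\quad v\in\mathcal P(\mathbf s),
\]
form a finite family $\Phi$ of continuous functions. Let $M(u)$ be their maximum. Clearly $\delta(u)M(u)\leq1$. By (F4), the divisor $cD_{\mathbf s}(u)$ is log canonical for all frames whenever $c>0$ and $cM(u)\leq1$. Using adapted frames, we see that $c\leq\delta(u)$ for every such $c$. Since $\delta(u)$ is finite, this shows that $M(u)>0$ and $\delta(u)=1/M(u)$. By $(*)$, a valuation realizing the maximum is a minimizer.

Translations of $G$ preserve each $V_A$, so they permute the minimizing centres. In particular, some minimizing centre passes through $\one$. Let $Z$ be one of least dimension, and let $Z'$ be any other. Choose a frame adapted both to a minimizer with centre $Z$ and to a minimizer with centre $Z'$. By $(*)$ and (F3), a component of $Z\cap Z'$ through $\one$ is again a minimizing centre. It must equal $Z$, so $Z\subset Z'$. We put $Z(u):=Z$.

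For $z\in Z$, we can take $Z'=z^{-1}Z$, and comparing dimensions gives $Z=z^{-1}Z$. Thus $Z$ is an irreducible closed subgroup, that is, a subtorus. Being the centre of a valuation, it is not $G$.

Finally, let $u'$ be so close to $u$ that every member of $\Phi$ which is maximal at $u'$ is also maximal at $u$. By $(*)$, the set $Z(u')$ is a log canonical centre of $\delta(u')D_{\mathbf s}(u')$ for some frame $\mathbf s$. By (F4), it is the centre of a log canonical place $v\in\mathcal P(\mathbf s)$. The corresponding member of $\Phi$ is maximal at $u'$, hence at $u$. So $v$ is a minimizer at $u$, and $Z(u)\subset Z(u')$.
\end{proof}

\subsection{The two alternatives}
We put $R:=8n(n+1)2^{n^2}\rho$, which depends neither on $u$ nor on $r$, and define
\begin{align*}
\Lambda(u)&:=\{m\in\Lambda\mid\chi^m=1\text{ on }Z(u)\},\\
W(u)&:=\mathrm{span}_\R\{m\in\Lambda(u)\mid|m|_u\leq R\}.
\end{align*}
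For $u'$ close to $u$, we have $\Lambda(u')\subset\Lambda(u)$ by Lemma \ref{centre}. Also, every $m\in\Lambda$ with $|m|_{u'}\leq R$ satisfies $|m|_u\leq R$, because $\Lambda$ is discrete. Hence
\begin{equation}\label{semi}
W(u')\subset W(u)\qquad\text{for all $u'$ sufficiently close to $u$}.
\end{equation}
Now fix $u$, and let $v$ be a minimizer at $u$ with centre $Z:=Z(u)$.

\subsubsection*{Case 1}
Suppose that $Z\neq\{\one\}$. We claim that
\begin{equation}\label{proper}
0<\dim W(u)<n.
\end{equation}
The rank $d$ of $\Lambda(u)$ is $n-\dim Z$, so $0<d<n$. It remains to find a non-zero vector $m\in\Lambda(u)$ with $|m|_u\leq R$.

By \eqref{delta} we have $S_u(v)\geq a(v)\frac{rN}{n+1}$. Since $\sum_Ap_A(u)|A|=N$, there are a set $A$ with $p_A(u)>0$ and a non-zero $s\in V_A$ with $v(s)\geq a(v)\frac r{n+1}$. By (F2), the function $s$ vanishes to order at least $\frac r{n+1}$ at every point of $Z$.

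The elements of $V_A$ with this property form a non-zero subspace which is invariant under translations by $Z$. This subspace contains a common eigenvector of these translations, and the exponents of such an eigenvector lie in one coset of $\Lambda(u)$. Divide it by one of its monomials. We obtain a Laurent polynomial $f\neq0$ with
\[
\ord_\one(f)\geq\frac r{n+1},
\]
whose exponents $m$ lie in $\Lambda(u)$ and satisfy $|m|_u\leq2\lambda\rho\leq4r\rho$.

Choose a reduced basis $b_1,\ldots,b_d$ of $\Lambda(u)$ for the Euclidean norm $|\cdot|_u$, so that $\prod|b_i|_u$ is at most $2^{n^2}$ times the covolume of $\Lambda(u)$ in this norm \cite[Proposition 1.6]{LLL}. Put $\ell:=\min_i|b_i|_u$. By Cramer's rule and Hadamard's inequality, an exponent $m=\sum k_ib_i$ of $f$ satisfies
\[
|k_i|\leq2^{n^2}\frac{|m|_u}{|b_i|_u}\leq2^{n^2}\frac{4r\rho}{\ell}.
\]
Up to a monomial factor, $f$ is therefore a polynomial of degree at most $8n2^{n^2}r\rho/\ell$ in the functions $\chi^{b_1},\ldots,\chi^{b_d}$. Their differentials at $\one$ are independent, so this degree bounds $\ord_\one(f)$. We get $\ell\leq R$, which proves \eqref{proper}.

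\subsubsection*{Case 2}
Suppose that $Z=\{\one\}$. We claim that
\begin{equation}\label{cover}
\mu(Q_u)\leq\frac nr.
\end{equation}
We first explain how a log canonical centre of dimension zero yields lattice points.

\begin{lemma}\label{points}
Let $s_1,\ldots,s_k$ be non-zero Laurent polynomials whose Newton polytopes lie in compact convex sets $P_1,\ldots,P_k$, and let $c_1,\ldots,c_k\geq0$. If $\Delta=\sum c_i\dv(s_i)$ is log canonical and $\{\one\}$ is one of its log canonical centres, then every translate of $P=\sum c_iP_i$ meets $\Lambda$.
\end{lemma}

\begin{proof}
Let $b_1,\ldots,b_n$ be a basis of $\Lambda$, let $T$ be the convex hull of $0,b_1,\ldots,b_n$, and put $w_j:=\chi^{b_j}$. Define $\xi\colon G\to\R^n$ by $|\chi^m|=e^{\langle m,\xi\rangle}$ for all $m\in\Lambda$. Let $v$ be a log canonical place of $\Delta$ with centre $\{\one\}$. For $t\in\R^n$ and $0<\epsilon<1$, consider the plurisubharmonic function
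\begin{align*}
\psi:={}&2(1-\epsilon)\sum_ic_i\log|s_i|+\epsilon\,a(v)\log\sum_j|w_j-1|^2\\
&+\epsilon\log\Big(1+\sum_j|w_j|^2\Big)+2\langle t,\xi\rangle.
\end{align*}
It has the following properties.
\begin{itemize}
\item The current $i\partial\bar\partial\psi$ dominates a K\"ahler form on $G$, thanks to the third term.
\item The function $e^{-\psi}$ is locally integrable on $G\setminus\{\one\}$, by (F1).
\item It is not integrable near $\one$. Indeed, let $\zeta$ be a local equation of the divisor defining $v$ at a general point. Since $v(\Delta)=a(v)$ and $v(w_j-1)\geq1$, the pull-back of $e^{-\psi}$ is at least a positive constant times $|\zeta|^{-2a(v)}$. The squared Jacobian is comparable to $|\zeta|^{2a(v)-2}$, and $|\zeta|^{-2}$ is not integrable.
\item We have $\psi\leq2h(\xi)+C$ for some constant $C$, where $h$ is the support function of
\[
P_\epsilon:=t+(1-\epsilon)P+\epsilon(a(v)+1)T.
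\]
\end{itemize}

Let $\Omega$ be the invariant form $\frac{\dd w_1}{w_1}\wedge\ldots\wedge\frac{\dd w_n}{w_n}$, and let $\nu$ be a Haar measure on $G$. Take a smooth function $\theta$ with compact support which equals $1$ near $\one$. The $\bar\partial$-closed $(n,1)$-form $\bar\partial\theta\wedge\Omega$ has compact support in $G\setminus\{\one\}$, so it is square integrable with weight $e^{-\psi}$. We apply H\"ormander's theorem \cite[Corollary 5.3]{Dem}: on a Stein manifold, if $i\partial\bar\partial\psi$ dominates a K\"ahler form, then every such form is $\bar\partial$ of an $(n,0)$-form which is square integrable with the same weight. This gives a function $\eta$ with
\[
\bar\partial\eta=\bar\partial\theta,\qquad\int_G|\eta|^2e^{-\psi}\,\dd\nu<\infty.
\]
Near $\one$ the function $\eta$ is holomorphic, and the third property forces $\eta(\one)=0$. Hence $f:=\theta-\eta$ is holomorphic on $G$, with $f(\one)=1$. By the fourth property,
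\[
\int_G|f|^2e^{-2h(\xi)}\,\dd\nu<\infty.
\]

Let $m\in\Lambda$ be an exponent occurring in the Laurent series of $f$. Parseval's identity on the fibres of $\xi$ gives
\[
\int_{\R^n}e^{2\langle m,\xi\rangle-2h(\xi)}\,\dd\xi<\infty.
\]
If $m$ were outside $P_\epsilon$, the integrand would exceed $1$ on an open cone. So $P_\epsilon$ meets $\Lambda$ for every $\epsilon$. Letting $\epsilon\to0$ and using that $\Lambda$ is discrete, we see that $t+P$ meets $\Lambda$.
\end{proof}

We turn to \eqref{cover}. Let $g$ be the gauge function of $Q_u$. For non-empty $A$ with $p_A(u)>0$, let $t_A$ be the barycentre of $\Pi_A(u)$. For non-zero $s\in V_A$, let $\deg(s)$ be the maximum of $g(m-t_A)$ over the exponents $m$ of $s$. The Newton polytope of $s$ then lies in $t_A+\deg(s)Q_u$.

The function $\deg$ defines a second filtration of $V_A$. Choose a basis $\mathbf s_A$ adapted to it and to $v$. Since the monomial basis is adapted to $\deg$ as well, we have
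\[
\sum_{s\in\mathbf s_A}\deg(s)=\sum_{m\in A}g(m-t_A).
\]
By $(*)$, the divisor $\delta(u)D_{\mathbf s}(u)$ is log canonical, and $\{\one\}$ is one of its log canonical centres. Lemma \ref{points} shows that every translate of $\kappa Q_u$ meets $\Lambda$, where
\[
\kappa=\delta(u)\sum_Ap_A(u)\sum_{m\in A}g(m-t_A).
\]
Using Jensen's inequality, then \eqref{unfold}, and finally \eqref{delta}, we obtain
\[
\kappa\leq\delta(u)\int_{Q_u}g(y)\,\dd y=\delta(u)\frac{n}{n+1}N\leq\frac nr.
\]
This proves \eqref{cover}.

\subsection{Choice of the diagonal matrix}
Let $\mathcal W$ be the set of subspaces $W\subset\R^n$ which are spanned by vectors of $\Lambda$ and satisfy $0<\dim W<n$. The next lemma shows that Case 1 cannot occur at all points of a large ball.

\begin{lemma}\label{top}
There is a bounded open ball $B\subset E$, depending only on $\Lambda$ and $R$, with the following property. No map $B\to\mathcal W$, $u\mapsto W(u)$, satisfies \eqref{semi} at every point and has each $W(u)$ spanned by vectors $m\in\Lambda$ with $|m|_u\leq R$.
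\end{lemma}

\begin{proof}
For $W\in\mathcal W$ of dimension $d$, let $\beta_W\in\bigwedge^d\Lambda$ be the exterior product of a basis of $W\cap\Lambda$. Let $\beta_{W,I}$ be its standard coordinates, indexed by the $d$-element sets $I\subset\{1,\ldots,n\}$. Writing $u(I):=\sum_{i\in I}u_i$, we define the closed convex set
\[
C_W:=\Big\{u\in E\ \Big|\ \sum_Ie^{-2u(I)}\beta_{W,I}^2\leq(3R)^{2n}\Big\}.
\]
A bounded subset of $E$ meets only finitely many $C_W$, because $\bigwedge^d\Lambda$ is discrete and $\beta_W$ determines $W$. If $W$ is spanned by vectors $m\in\Lambda$ with $|m|_u\leq R$, then Hadamard's inequality shows that $C_W$ contains the ball of radius $1$ about $u$.

Consider a chain $\mathfrak c=(W_0\subsetneq\ldots\subsetneq W_p)$ in $\mathcal W$, and put $C_{\mathfrak c}:=\bigcap_iC_{W_i}$. Let $I_i$ be the set of positions in which a non-zero vector of $W_i$ can have its first non-zero entry. Then
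\[
\emptyset\neq I_0\subsetneq\ldots\subsetneq I_p\subsetneq\{1,\ldots,n\},\qquad\beta_{W_i,I_i}\neq0.
\]
The $p+1$ linear forms $u(I_i)$ are therefore independent on $E$, and they are bounded below on $C_{\mathfrak c}$. If $C_{\mathfrak c}$ is not empty, it follows that $C_{\mathfrak c}\cong\R^l\times C'$, where $l\leq n-2-p$ and $C'$ is a closed convex set containing no line. Such a set $C'$ is either compact or homeomorphic to a closed half-space. Denoting by $H_c^*$ integral sheaf cohomology with compact supports \cite[Chapter III]{Ive}, we conclude that
\begin{equation}\label{vanish}
H_c^{n-1}(\R^p\times C_{\mathfrak c})=H_c^{n-1-p-l}(C')=0.
\end{equation}

Let $\Sigma_{\mathfrak c}\subset\ell^1(\mathcal W)$ be the simplex of probability vectors supported in $\mathfrak c$, and define
\[
Y:=\bigcup_{\mathfrak c}\Sigma_{\mathfrak c}\times C_{\mathfrak c}\subset\ell^1(\mathcal W)\times E.
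\]
Over a compact subset of $E$ only finitely many chains contribute. Hence $Y$ is locally compact, and the projection $\pi\colon Y\to E$ is proper.

Let $Y_p\subset Y$ be the closed subset on which the probability vector has at most $p+1$ non-zero entries. Then $Y_{-1}=\emptyset$ and $Y_{n-2}=Y$. Moreover, $Y_p\setminus Y_{p-1}$ is the topological disjoint union of the spaces $\R^p\times C_{\mathfrak c}$ over the chains with $p+1$ members. By \eqref{vanish} and the exact sequences
\[
H_c^{n-1}(Y_p\setminus Y_{p-1})\to H_c^{n-1}(Y_p)\to H_c^{n-1}(Y_{p-1}),
\]
we get $H_c^{n-1}(Y)=0$.

The group $H_c^{n-1}(Y)$ is the direct limit of the groups $H_c^{n-1}(\pi^{-1}B)$ over open balls $B\subset E$ about the origin. The groups $H_c^{n-1}(B)\cong\Z$ are identified with each other by extension by zero, which commutes with $\pi^*$. Consequently, for a sufficiently large ball $B$, the map
\begin{equation}\label{zero}
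\pi^*\colon H_c^{n-1}(B)\to H_c^{n-1}(\pi^{-1}B)
\end{equation}
is zero. We fix such a ball. It depends only on $\Lambda$ and $R$.

Suppose that a map as in the statement exists. For $u\in B$, choose $0<\epsilon_u\leq1$ such that $W(u')\subset W(u)$ whenever $u'\in B$ and $|u'-u|<\epsilon_u$. Let $U_W$ be the set of points of $B$ at distance less than $\epsilon_u/2$ from some $u$ with $W(u)=W$. These sets are open, they cover $B$, and $U_W\subset C_W$. In particular, only finitely many are non-empty.

If $U_W$ meets $U_{W'}$, there are $u,u'$ with $W(u)=W$, $W(u')=W'$ and $|u-u'|<\max(\epsilon_u,\epsilon_{u'})$. So one of $W,W'$ contains the other. A partition of unity $(\phi_W)$ subordinate to this cover therefore defines a continuous section
\[
B\to\pi^{-1}B,\qquad u\mapsto\big((\phi_W(u))_W,u\big)
\]
of $\pi$. A section is a proper map, so \eqref{zero} is injective. This is a contradiction.
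\end{proof}

We can now conclude. By \eqref{semi}, \eqref{proper} and Lemma \ref{top}, for every $r$ there is a point $u_r\in B$ at which Case 2 occurs. By \eqref{cover},
\[
\mu(K_{u_r})=\lambda\,\mu(Q_{u_r})\leq\frac nr\binom{n+r}{n}^{1/n}.
\]
The right-hand side tends to $n/(n!)^{1/n}$ as $r\to\infty$. The ball $B$ does not depend on $r$, so a subsequence of $(u_r)$ converges to some $u\in E$. Along this subsequence $K_{u_r}\subset(1+o(1))K_u$, and therefore $\mu(K_u)\leq n/(n!)^{1/n}$. As $\vol(K_u)=1$, this is the assertion of Theorem \ref{thm2}.\qed

\section{Proof of Theorem \ref{thm1}}
Let $\Gamma=x+\Lambda$ be a unimodular grid with $\Nm(y)\geq2^{-n}$ for all $y\in\Gamma$. Both parts of the conjecture follow once we show that $\Gamma=e^u(\Z+\frac12)^n$ for some $u\in E$.

No point of $\Gamma$ has a vanishing coordinate. For $\sigma\in\{\pm1\}^n$, let $\Gamma_\sigma$ be the set of points of $\Gamma$ whose coordinates have the signs $\sigma$. For $y\in\Gamma_\sigma$, the inequality of arithmetic and geometric means gives
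\begin{equation}\label{amgm}
\langle\sigma,e^{-u}y\rangle=\sum_je^{-u_j}|y_j|\geq n\Nm(y)^{1/n}\geq\frac n2,
\end{equation}
and the left-hand side can equal $\frac n2$ only if $y=\frac12e^u\sigma$. We define
\begin{align*}
h_\sigma(u)&:=\min\big(\{n\}\cup\{\langle\sigma,e^{-u}y\rangle\mid y\in\Gamma_\sigma\}\big),\\
K_u&:=\{z\in\R^n\mid\langle\sigma,e^{-u}z\rangle\leq h_\sigma(u)\text{ for all }\sigma\}.
\end{align*}
Locally in $u$, only finitely many points compete for the minimum, so each $h_\sigma$ is continuous. Let $\Diamond$ be the closed $\ell^1$-ball of radius $\frac n2$, whose volume is $n^n/n!$. By \eqref{amgm} we have
\[
\Diamond\subset e^{-u}K_u\subset2\Diamond.
\]
Thus $(K_u)$ is an admissible family.

By construction, the interior of $K_u$ misses $\Gamma$, so $\mu(K_u)\geq1$ for all $u$. Theorem \ref{thm2} now provides $u\in E$ with $\vol(K_u)\leq n^n/n!$, and this forces $e^{-u}K_u=\Diamond$.

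We claim that $h_\sigma(u)=\frac n2$ for every $\sigma$. Indeed, $\langle\sigma',\frac12\sigma\rangle\leq\frac n2-1$ for all $\sigma'\neq\sigma$. If $h_\sigma(u)>\frac n2$, then $e^{-u}K_u$ would contain $\frac{1+\epsilon}2\sigma$ for small $\epsilon>0$, and this point is not in $\Diamond$.

By the case of equality in \eqref{amgm}, all $2^n$ points $\frac12e^u\sigma$ belong to $\Gamma$. Taking differences, we find $e^u\Z^n\subset\Lambda$. Both lattices are unimodular, so they coincide, and $\Gamma=e^u(\Z+\frac12)^n$.\qed

\end{document}
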